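\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\tH}{\widetilde H}
\newcommand{\hA}{\widehat A}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Torsion-Free Amenable Monsters with Decidable Word Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an infinite finitely generated simple amenable group which is torsion-free. Moreover, this group is verbally complete, all its proper finitely generated subgroups are virtually abelian, and its word problem is decidable. It can be obtained as a quotient of any non-elementary torsion-free cubulated hyperbolic group.

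For this purpose we develop a small cancellation technique for a class of torsion-free abelian extensions of cubulated hyperbolic groups. Finite subgroups of the hyperbolic quotient produce F{\o}lner sets, while the abelian kernel prevents the torsion from lifting.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Many finitely generated groups with exotic properties, often called \emph{monsters}, are limits of hyperbolic groups. Classical examples are Olshanskii's non-cyclic torsion-free groups with cyclic proper subgroups \cite{Ol79,Ol93}, Guba's divisible group \cite{Guba}, and the verbally complete groups of Mikhajlovskii and Olshanskii \cite{MO}. Here a group $G$ is \emph{verbally complete} if the equation $w(y_1,\dots,y_r)=g$ has a solution in $G$ for every $g\in G$ and every non-trivial element $w$ of a free group.

Two natural questions measure how tame a monster can be.
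\begin{enumerate}
\item[(a)] Can its word problem be decidable?
\item[(b)] Can it be amenable?
\end{enumerate}
The first question has a strong positive answer. Darbinyan \cite{Dar} constructed torsion-free Tarski monsters and verbally complete groups whose word and conjugacy problems are decidable in polynomial time.

The second question is of a different nature, since small cancellation constructions tend to preserve non-amenability. This is how Olshanskii solved the von Neumann problem \cite{Ol80}. Amenable limits of hyperbolic groups were constructed by Olshanskii, Osin and Sapir \cite{OOS}, but those are extensions of infinite locally finite groups by $\Z$.

Even simplicity is hard to combine with amenability. A finitely generated elementary amenable simple group is finite \cite{Chou}. The first infinite finitely generated simple amenable groups were found by Juschenko and Monod \cite{JM}. Nekrashevych \cite{Nek} gave examples of intermediate growth, and a finitely presented example was recently announced in \cite{OAI}. The groups of \cite{JM,Nek} are generated by finite alternating subgroups, and the proofs of simplicity depend on this torsion. In the other direction, the torsion-free simple groups of Burger and Mozes \cite{BM} contain non-abelian free subgroups, and finitely generated left-orderable simple groups are never amenable \cite{Mor}.

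To the best of our knowledge, no infinite finitely generated group was known to be simple, amenable and torsion-free at the same time. In this paper we construct such a group, and we construct it as a monster.

\section{Main results}

\subsection{Main theorem}
We call a group \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex.

\begin{theorem}\label{main}
Let $G_0$ be a non-elementary torsion-free cubulated hyperbolic group. Then $G_0$ has an infinite quotient $G$ with the following properties.
\begin{enumerate}
\item[(i)] $G$ is torsion-free, simple and amenable.
\item[(ii)] Every proper finitely generated subgroup of $G$ is virtually abelian.
\item[(iii)] $G$ is verbally complete. In particular, $G$ is divisible.
\item[(iv)] The word problem in $G$ is decidable.
\end{enumerate}
The map $G_0\to G$ can be chosen to be injective on any given finite set.
\end{theorem}

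Taking for $G_0$ the free group of rank two, we obtain the following.

\begin{corollary}
There exists an infinite $2$-generated torsion-free simple amenable group.
\end{corollary}

Note that $G$ is not elementary amenable, although all its proper subgroups are. The assumption that $G_0$ is cubulated cannot be omitted, because groups with property (T) have no infinite amenable quotients.

Part (ii) is weaker than the Tarski property, and we do not know whether amenable Tarski monsters exist. Unlike \cite{Dar}, we make no claims about time complexity, the conjugacy problem or lacunary hyperbolicity.

\subsection{Outline of the construction}
One obtains a F{\o}lner set by passing to a quotient in which a certain large subgroup of infinite index becomes finite. This creates torsion. We therefore approximate $G$ by subgroups of torsion-free extensions $\tH$ of hyperbolic groups $H$ by permutation modules. The absence of torsion in $\tH$ is guaranteed by a local condition on a cocycle (Section \ref{s:models}).

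In Section \ref{s:sc} we show that this condition survives small cancellation. In Section \ref{s:fill} we make a subgroup finite and construct a new cocycle which controls the new torsion. The same operation moves prescribed elements out of the abelian kernel, so that no kernel remains in the limit. Section \ref{s:eq} deals with equations, and Section \ref{s:proof} combines these operations. Two technical lemmas are proved in the Appendix.

The general scheme is that of Olshanskii \cite{Ol93}, as used in \cite{Dar}. We rely on the theorems of Agol \cite{Agol} and Wise \cite{Wise}, and on the cubulation criterion of Futer and Wise \cite{FW}. For a related use of cubical small cancellation see Arenas \cite{Are}. The control of torsion through cohomological goodness comes from Linnell and Schick \cite{LS} and Schreve \cite{Sch}. Lemma \ref{alt} is in the spirit of Wilton \cite{Wil}. The induction in Lemma \ref{hyp} is inspired by the acyclic groups of Otto \cite{Otto} and the retra-products of Januszkiewicz and \'Swi\k{a}tkowski \cite{JS}.

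\section{Preliminaries}

\subsection{Subgroups of hyperbolic groups}
Let $H$ be a hyperbolic group. A subgroup is \emph{thin} if it is quasiconvex and has infinite index. It is \emph{suitable} if it is non-elementary and normalizes no non-trivial finite subgroup. For $x$ of infinite order, $E(x)$ denotes the maximal elementary subgroup containing $x$. Two such elements are \emph{commensurable} if they have conjugate non-zero powers.

\begin{lemma}\label{elements}
Let $H_0\le H$ be non-elementary.
\begin{enumerate}
\item[(a)] {\rm(\cite[Proposition 1]{Min05})} Suppose that no finite index subgroup of $H_0$ is conjugate into one of the quasiconvex subgroups $C_1,\dots,C_k$. Then $H_0$ has an element of infinite order no non-zero power of which is conjugate into one of them.
\item[(b)] {\rm(\cite[\S3]{Ol93}, \cite[Lemma 5.6]{Hull})} If $H_0$ is suitable, then so are its normal subgroups of finite index, and $H_0$ contains arbitrarily many pairwise non-commensurable elements $x$ with $E(x)=\langle x\rangle$.
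\end{enumerate}
\end{lemma}

Let $C,C'$ be quasiconvex. For each $\rho$, the intersections of the $\rho$-neighborhoods of $hC$ and $h'C'$ have uniformly bounded diameter, over all pairs for which $hCh^{-1}\cap h'C'h'^{-1}$ is finite. We say that such cosets have \emph{bounded overlaps}.

We use the standard \emph{local-to-global principle} in the following form (cf.\ \cite{Git}). Let $q_0p_1q_1p_2\dots$ be a broken geodesic whose segments stay uniformly close to cosets of finitely many quasiconvex subgroups. Suppose that the coset of each $p_i$ has bounded overlaps with those of $q_{i-1}$, $q_i$ and $p_{i+1}$. If all $p_i$ are long enough, then the path is a quasi-geodesic with uniform constants.

\begin{lemma}\label{products}
A non-elementary hyperbolic group is not a finite union of sets $h_0C_1h_1\cdots C_kh_k$ with all $C_i$ thin.
\end{lemma}
\begin{proof}
Choose $v$ by Lemma \ref{elements}(a) for all the subgroups involved. If $v^n$ lies in one of the sets, then a geodesic from $1$ to $v^n$ lies in a bounded neighborhood of $k$ cosets. Each of them has bounded overlap with $\langle v\rangle$, so $n$ is bounded.
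\end{proof}

\begin{theorem}[Dehn filling]\label{dehn}
Let $K\le H$ be malnormal and quasiconvex, let $J\le H$ be quasiconvex, and let $\Psi\subset H$ be finite. There is a finite subset of $K\setminus\{1\}$ with the following property. Suppose that $R_K\lhd K$ avoids this subset, that $K/R_K$ is a non-abelian free group, and that $hR_Kh^{-1}\le J$ whenever $J\cap hKh^{-1}$ is infinite. Let $\pi\colon H\to H'=H/\langle\!\langle R_K\rangle\!\rangle$. Then:
\begin{enumerate}
\item[(a)] $H'$ is hyperbolic, $K/R_K$ embeds in it as an almost malnormal subgroup, and $\pi$ is injective on $\Psi$;
\item[(b)] every finite subgroup of $H'$ is the isomorphic image of a subgroup of $H$;
\item[(c)] $\pi(J)$ is quasiconvex and misses $\pi(\Psi\setminus J)$, and the kernel of $\pi|_J$ is generated by the subgroups $hR_Kh^{-1}$ with $J\cap hKh^{-1}$ infinite.
\end{enumerate}
\end{theorem}

For (a) see \cite{Osin}, and for (b) see \cite[\S4]{GM}. Part (c) is \cite[Propositions 4.3--4.5]{AGM}, extended to groups with torsion in \cite[Appendix B]{MM}. Since $K/R_K$ is free, relative quasiconvexity of $\pi(J)$ implies its quasiconvexity.

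\subsection{Cubulated hyperbolic groups}
Denote by $\cC$ the class of non-elementary cubulated hyperbolic groups without non-trivial finite normal subgroups. A hyperbolic group with a cubulated subgroup of finite index is cubulated \cite[Lemma 7.14]{Wise}.

Let $X$ be a cubulation of $H\in\cC$, with base vertex $o$ and set of hyperplanes $\cH$. We always subdivide $X$ once. Then the hyperplanes have an invariant co-orientation, finite subgroups fix vertices, and elements of infinite order have combinatorial axes \cite{Hag07}. An edge path spells a word in $\cH^{\pm1}$. The word of a closed path is trivial modulo commutation of crossing hyperplanes.

Hyperplane stabilizers are quasiconvex. One can choose $X$ \emph{essential}, meaning that no half-space lies in a bounded neighborhood of its hyperplane \cite{CS}. In that case the stabilizers are thin.

We write $A_\Gamma$ for the right-angled Artin group of a graph $\Gamma$. A statement holds for \emph{deep enough} $L$ if it holds for all normal subgroups $L$ of finite index contained in some fixed subgroup of finite index.

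\begin{theorem}\label{special}
Let $H\in\cC$, with cubulation $X$.
\begin{enumerate}
\item[(a)] Products of finitely many quasiconvex subgroups are closed in the profinite topology of $H$.
\item[(b)] A deep enough $L$ is torsion-free, and spelling paths embeds $L$ in $A_\Delta$, where $\Delta$ is the crossing graph of the hyperplanes of $L\backslash X$. The profinite topology of $A_\Delta$ induces that of $L$.
\item[(c)] Every torsion-free subgroup of finite index in $H$ has torsion-free profinite completion.
\end{enumerate}
\end{theorem}

Part (b) follows from \cite{Agol,HW,Hag08}, and (a) from these papers and \cite{Min06}. Part (c) holds because these subgroups have finite cohomological dimension and are good in the sense of Serre \cite{MZ,Sch}.

A \emph{cubical presentation} $\langle M\mid Y_1,\dots,Y_s\rangle$ consists of local isometries $Y_i\to M$ of non-positively curved cube complexes. Its group is $\pi_1M/\langle\!\langle\pi_1Y_i\rangle\!\rangle$. A \emph{piece} of $Y_i$ is the intersection of a lift $\widetilde Y_i\subset\widetilde M$ with a different lift of some $Y_j$, or with the carrier of a hyperplane disjoint from $\widetilde Y_i$. Let $\|Y_i\|$ be the systole of $Y_i$.

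\begin{theorem}[{\cite[Theorem 3.5]{FW}}]\label{fw}
Suppose that $M$ and all $Y_i$ are compact, and that each $Y_i$ deformation retracts to a closed geodesic. Suppose that each hyperplane of $Y_i$ has embedded carrier and contractible complement. If all pieces and all hyperplane carriers of each $Y_i$ have diameter less than $\|Y_i\|/20$, then the group of the presentation is cubulated.
\end{theorem}

\section{A class of torsion-free extensions of hyperbolic groups}\label{s:models}

For an $H$-set $\Omega$, let $\Z[\Omega]$ and $(\Z/m)[\Omega]$ be the modules of finitely supported functions on $\Omega$. A \emph{cocycle} is a map $\beta$ satisfying $\beta(gh)=\beta(g)+g\beta(h)$.

\begin{definition}
A \emph{model} $(H,\Omega,m,\beta)$ consists of a group $H\in\cC$, an $H$-set $\Omega$ with finitely many orbits and thin stabilizers, an integer $m\ge2$, and a cocycle $\beta\colon H\to(\Z/m)[\Omega]$, such that
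\begin{equation}\tag{$*$}
\text{each $c\in H$ of prime order fixes some $\omega\in\Omega$ with $\beta(c)(\omega)\ne0$.}
\end{equation}
The \emph{group of the model} is
\[
\tH=\{(\xi,h)\in\Z[\Omega]\rtimes H\mid \xi\equiv\beta(h)\bmod m\}.
\]
\end{definition}

A bar will denote projection to $H$. Write $\xi(O)$ for the sum of $\xi$ over $O\subset\Omega$. If $g$ preserves $O$, then
\begin{equation}\label{conj}
\beta(hgh^{-1})(hO)=\beta(g)(O).
\end{equation}
Hence it is enough to check $(*)$ on representatives of the finitely many conjugacy classes of elements of prime order.

\begin{lemma}\label{tf}
The group $\tH$ is torsion-free, and its subgroups with finite image in $H$ are virtually abelian.
\end{lemma}
\begin{proof}
The kernel of $\tH\to H$ is free abelian. If $(\xi,c)$ has prime order $p$, then so has $c$. For $\omega$ as in $(*)$, the $\omega$-coordinate of $(\xi,c)^p$ is $p\xi(\omega)\ne0$, a contradiction.
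\end{proof}

\begin{definition}
Given a model, a subgroup $H_0\le H$ is \emph{ample} if it is suitable and, for some cubulation of $H$, no finite index subgroup of $H_0$ stabilizes a hyperplane or a point of $\Omega$.
\end{definition}

\begin{lemma}\label{dich}
If $H_0\le H$ is not ample, then a finite index subgroup of $H_0$ lies in a thin subgroup. Every non-trivial normal subgroup of $H$ is ample.
\end{lemma}
\begin{proof}
Take an essential cubulation. Elementary subgroups are thin, and so are the stabilizers of hyperplanes and points. The normalizer of a non-trivial finite subgroup is quasiconvex, and it has infinite index because $H$ has no non-trivial finite normal subgroups. This proves the first claim. A non-trivial normal subgroup is infinite, so its limit set is $\partial H$, which is not the case for a thin subgroup.
\end{proof}

From now on, $P$ is a free group with a finite basis $S$.

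\begin{definition}
A \emph{marking} is a homomorphism $\varphi\colon P\to\tH$ to the group of a model such that $\bar\varphi\colon P\to H$ is onto. Two markings \emph{agree} on $B\subset P$ if their kernels have the same intersection with $B$.
\end{definition}

\begin{lemma}\label{re}
There is an algorithm which enumerates finite descriptions of all markings. Given such a description, membership in $\ker\varphi$ is decidable.
\end{lemma}
\begin{proof}
A description lists a presentation of $H$, generators of the stabilizers of orbit representatives, the number $m$, and the values of $\beta$ and $\varphi$ on generators.

Hyperbolicity can be detected and a hyperbolicity constant computed \cite{Pap}. We can then solve the word problem, list the finite subgroups up to conjugacy, and check that no non-trivial one is normal. Such a group is non-elementary if and only if it is not metabelian, which can be detected. Being cubulated is certified by an isomorphism between a subgroup of finite index and the fundamental group of a compact non-positively curved cube complex.

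Quasiconvexity can be detected, and for quasiconvex subgroups membership is decidable and intersections are computable \cite{KMW}. By finiteness of height \cite{GMRS}, a quasiconvex subgroup of $H\in\cC$ is thin if and only if finitely many of its conjugates have trivial intersection. So thinness can be detected, and we can compute in $\Z[\Omega]\rtimes H$. The remaining conditions are verified by finitely many computations and searches.
\end{proof}

\section{Small cancellation over models}\label{s:sc}

\subsection{Adding relations}

\begin{proposition}\label{sc}
Let $\tH$ be the group of a model, and let $\tH_0\le\tH$ have ample image $H_0$. Let $N\lhd H$ be torsion-free of finite index, and let $\Phi\subset\tH$ be a finite set with $\bar\Phi\subset H_0N$. Then there is a homomorphism $\theta\colon\tH\to\tH'$ to the group of another model, covering an epimorphism $\pi\colon H\to H'$, such that:
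\begin{enumerate}
\item[(a)] $\theta(\Phi)\subset\theta(\tH_0)$ and $\ker\pi\le N$;
\item[(b)] $\theta$ is injective on $\Phi$, and $\pi$ is injective on $\bar\Phi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a cubulation $X$ as in the definition of ampleness. Its hyperplane stabilizers are thin.

\step{Step 1. Enlarging $\Omega$.}
Let $\sigma(h)\in\Z[\cH]$ be the signed sum of the hyperplanes crossed by a path from $o$ to $ho$. This is a cocycle. Let $\Omega_1$ consist of two copies of $\Omega\sqcup\cH$, and embed $\tH$ in $\Z[\Omega_1]\rtimes H$ by
\[
(\xi,h)\mapsto\big((\xi+\sigma(h))\oplus(-\xi-\sigma(h)),\,h\big).
\]
Reduction modulo $m$ gives a model $(H,\Omega_1,m,\beta_1)$. We identify $\tH$ with its image. The first component of every element of $\tH$ now has total sum zero.

\step{Step 2. A free subgroup.}
Multiply the elements of $\Phi$ on the right by elements of $\tH_0$ to get $e_1,\dots,e_k$ with images $t_i\in N\setminus\{1\}$. Add three more such elements $e_{k+1},e_{k+2},e_{k+3}$, chosen in $\tH_0$.

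By Lemma \ref{elements}, there is $y\in H_0\cap N$ of infinite order no non-zero power of which fixes a point of $\Omega_1$. There are also $x_i\in H_0\cap N$ with $E(x_i)=\langle x_i\rangle$ and $t_i\notin\langle x_i\rangle$, such that $y,x_1,\dots,x_{k+3}$ are pairwise non-commensurable. For a large $n$ put
\[
k_i=t_ix_i^ny^nx_i^n,\qquad K=\langle k_1,\dots,k_{k+3}\rangle\le N .
\]

Call the cosets of $E(y)$ and of the $\langle x_i\rangle$ \emph{lines}. Distinct lines have bounded overlaps. A reduced word in the $k_i$ traces long segments of lines, separated by bounded gaps, and consecutive lines are distinct. So it traces a uniform quasi-geodesic. Hence $K$ is a proper quasiconvex subgroup, freely generated by the $k_i$. These paths contain long segments of $y$-lines, which have bounded overlaps with the cosets of point stabilizers. Therefore $K$ acts freely on $\Omega_1$.

Suppose that $K\cap gKg^{-1}\ne1$. Then a bi-infinite path of the above kind has the same ends as the $g$-translate of another one. The two paths follow the same lines in the same directions. Each $y$-line comes from a letter $k_i^{\pm1}$, and its two neighboring lines determine $i$ and the sign. Thus, after multiplying $g$ on both sides by elements of $K$, we may assume that $g$ preserves both $t_i\langle x_i\rangle$ and $t_ix_i^ny^n\langle x_i\rangle$. This forces $g=1$. So $K$ is malnormal, and in particular thin.

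Lift each $k_i$ to an element of $e_i\tH_0$. This defines a homomorphism $K\to\tH$, $g\mapsto(b(g),g)$. Put $a_j=k_{k+j}$ for $j=1,2,3$. Their lifts lie in $\tH_0$.

Note that $b(a_1)(O)=\pm1$ for some $\langle a_1\rangle$-orbit $O\subset\Omega_1$. Indeed, take the orbit of a hyperplane crossing the axis of $a_1$. The sum $\sigma(a_1)(O)$ does not depend on the base vertex, and a fundamental segment of the axis crosses exactly one member of $O$.

\step{Step 3. A finite $K$-set.}
Choose $v\in H$ of infinite order with no non-zero power conjugate into $K$. Then $K$ acts freely on $\Omega_2=\Omega_1\sqcup H/\langle v\rangle$. Let $\omega_0$ be the coset $\langle v\rangle$. Choose $\omega_1,\dots,\omega_d\in\Omega_1$ in distinct $K$-orbits, so that these orbits cover the supports of all $b(k_i)$ and meet every $H$-orbit of $\Omega_1$. For a large $\rho$ put
\[
Z_0=\{g\omega_j\mid g\in K,\ |g|_K\le\rho,\ 0\le j\le d\}.
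\]
We assume that $Z_0\supset\supp b(a_1)$.

Each $k_i$ restricts to a partial bijection of $Z_0$. It splits $Z_0$ into finite chains, one for each $\langle k_i\rangle$-orbit meeting $Z_0$. Adding sufficiently many new points, we extend these partial bijections to permutations of a finite set $Z$, so that:
\begin{itemize}
\item all cycles of $a_1$ have the same length $M$, different chains lie in different cycles, and some cycle misses $Z_0$;
\item $a_2$ is a single cycle;
\item $a_3$ transposes two new points which are consecutive for $a_2$, and its other cycles have odd length.
\end{itemize}
Then $\langle a_2,a_3\rangle$ maps onto $\Sym(Z)$. The inclusion of $Z_0$ extends to a $K$-map $\iota\colon\bigsqcup_jK\omega_j\to Z$. Pushing $b$ forward by $\iota$, we get a homomorphism
\[
\lambda\colon K\to\Z_0[Z]\rtimes\Sym(Z),
\]
where $\Z_0[Z]$ is the module of functions with sum zero.

The element $\lambda(a_1^M)$ is a function which takes the value $\pm1$ at some point $z$ and the value $0$ at some point $z'$. Subtracting its image under the transposition $(z\,z')$ gives $\pm(z-z')$. Therefore $\lambda$ maps $\langle a_1,a_2,a_3\rangle$ onto $\Z_0[Z]\rtimes\Sym(Z)$.

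\step{Step 4. Gluing along the fibers of $\iota$.}
Let $\cG$ be the bipartite graph with vertex set $\Omega_2\sqcup(H\times_KZ)$ and edges $(h,j)$, for $h\in H$ and $0\le j\le d$. The edge $(h,j)$ joins $h\omega_j$ to $[h,\iota(\omega_j)]$. We call $h$ its \emph{position}.

The positions of the edges at a vertex $\omega\in\Omega_2$ form finitely many $\Stab(\omega)$-orbits. They lie in pairwise distinct cosets of $K$, since $K$ acts freely on $\Omega_2$. The positions of the edges at a vertex $[h,z]$ lie in $hK$, at pairwise $K$-distance greater than $\rho$. Hence the positions along a reduced path in $\cG$ define a broken geodesic to which the local-to-global principle applies. For large $\rho$ this has the following consequences.

First, $\cG$ is a forest, and the points of any finite subset of $\Omega_1$ fixed in advance lie in distinct components.

Second, the stabilizer $J^+$ of the component of $\omega_1$ is quasiconvex. Indeed, it has finitely many orbits on the quasiconvex set of positions of that component.

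Third, every non-trivial intersection $J^+\cap hKh^{-1}$ is the stabilizer of a vertex $[h,z]$ of that component. Indeed, if one of its elements translated along a line in $\cG$, then the corresponding quasi-geodesic would stay uniformly close to $hK$. This is impossible, since its consecutive long segments lie in different cosets of $K$. Thus this finitely generated group fixes a vertex. The vertex is not in $\Omega_2$, and by malnormality it has the form $[h,z]$.

Delete from $\cG$ the vertices $H/\langle v\rangle$ and their edges. The group $H$ acts transitively on the components of the remaining forest. Let $J$ be the stabilizer of the component of $\omega_1$. Bass--Serre theory gives $J^+\cong J*\Z$. We obtain an $H$-map $\Omega_1\to H/J$ whose restriction to $\bigsqcup_{j\ge1}K\omega_j$ factors through $\iota$.

\step{Step 5. The relators.}
For $i\le k$ choose $v_i\in\langle a_1,a_2,a_3\rangle$ with $\lambda(k_iv_i)=1$. Choose non-commuting $u,u'\in\langle a_1,a_2,a_3\rangle\cap\ker\lambda$. For a large $q$ put
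\[
r_i=k_iv_i\,u^{iq+1}u'\,u^{iq+2}u'\cdots u^{iq+q}u',\qquad i=1,\dots,k.
\]
In the free group $K$, these words have length of order $q^2$, and their pieces have length $O(q)$. By Greendlinger's lemma, their normal closure $R_K$ in $K$ avoids any given finite set of non-trivial elements when $q$ is large. The group $K/R_K$ is free on $a_1,a_2,a_3$, and $R_K$ acts trivially on $Z$.

So Theorem \ref{dehn} applies to $K$ and $J^+$. Let $\pi\colon H\to H'=H/R$ be the filling. Then $R\le N$. A finite normal subgroup of $H'$ centralizes a finite index subgroup of $K/R_K$. By almost malnormality it lies in $K/R_K$, so it is trivial.

We show that $H'$ is cubulated. Let $\ell_i$ be the axis of $r_i$ in the Cayley tree of $K$. Its stabilizer in $H$ is $\langle r_i\rangle$. Let $\widetilde Y_i\subset X$ be the convex hull of a combinatorial axis of $r_i$. Its Hausdorff distance from $\ell_io$ is bounded independently of $q$ \cite{Hag08}. Take one translate $h\widetilde Y_i$ from each $N$-orbit, and divide it by $h\langle r_i\rangle h^{-1}\le N$. The resulting compact complexes form a cubical presentation over $N\backslash X$ with group $N/R$. Each of them deformation retracts to the image of the axis.

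Two distinct translates of the $\ell_i$ either lie in different cosets of $K$, or lie in one coset and share a segment of length $O(q)$. The cosets of $K$ have bounded overlaps with each other and with hyperplanes. Therefore all pieces and hyperplane carriers have diameter $O(q)$, while the systoles have order $q^2$. In particular, the carriers embed. The complement of a hyperplane is the convex region between two of its consecutive lifts, so it is contractible. By Theorem \ref{fw}, $N/R$ is cubulated. Hence $H'\in\cC$.

\step{Step 6. The new model.}
By Theorem \ref{dehn}(c), the subgroup $\pi(J^+)\cong\pi(J)*\Z$ is quasiconvex. So $\pi(J)$ is thin. Put $\Omega'=H'/\pi(J)$. By Step 4 and Theorem \ref{dehn}(c), the map $\Omega_1\to\Omega'$ can be made injective on any finite set fixed in advance.

The group $R$ acts trivially on $\Omega'$, and each $b(r_i)$ is pushed forward to zero because $\lambda(r_i)=1$. Hence the push-forward of $\beta_1$ descends to a cocycle $\beta'$ on $H'$.

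For each representative $c\in H$ of prime order, include $\supp\beta_1(c)$ in the finite set above. Then $(*)$ holds for $\pi(c)$. By Theorem \ref{dehn}(b), $(H',\Omega',m,\beta')$ is a model.

Let $\theta$ be the push-forward map. It kills the lifts of the $r_i$, so $\theta(e_i)\in\theta(\tH_0)$. This proves (a). For (b), we also include the supports of the elements of $\Phi$ in the finite set and use Theorem \ref{dehn}(a).
\end{proof}

\subsection{Removing the dependence on $N$}
Proposition \ref{sc} preserves the finite quotient $H/N$. To obtain a simple group, we must be able to change this quotient.

\begin{lemma}\label{alt}
Let $H\in\cC$. For arbitrarily large $n$, there is a homomorphism $H\to\Sym(n)$ with torsion-free kernel whose image contains $\Alt(n)$.
\end{lemma}

The proof is given in Subsection \ref{a:alt}.

\begin{corollary}\label{absorb}
Let $\tH$ be the group of a model, and let $\tH_0\le\tH$ have ample image. Let $\Phi$ be a finite subset of $\tH_0[\tH,\tH]$. Then there is a homomorphism $\theta\colon\tH_0[\tH,\tH]\to\tH'$ to the group of a model such that $\theta(\Phi)\subset\theta(\tH_0)$ and $\theta(\tH_0)$ maps onto $H'$. Moreover, $\theta$ is injective on $\Phi$ and covers a homomorphism which is injective on $\bar\Phi$.
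\end{corollary}
\begin{proof}
Apply Proposition \ref{sc} to some $N$ and to lifts of generators of $N$. We get a quotient of $H$ in $\cC$, with torsion-free kernel, in which the image of $H_0$ has finite index. Apply Lemma \ref{alt} to this quotient. For large $n$, the image of $H_0$ in $\Sym(n)$ contains $\Alt(n)$, since its index is bounded.

So the kernel $N_1$ of $H\to\Sym(n)$ is torsion-free, and $H_1=H_0N_1$ contains $[H,H]$. Restrict the original model to $H_1$. Now apply Proposition \ref{sc} to $N_1$ and to $\Phi$ enlarged by lifts of generators of $H_1$.
\end{proof}

\section{Making thin subgroups finite}\label{s:fill}

\subsection{Hyperbolic quotients of right-angled Artin groups}
Let a finite group $Q$ act on two finite graphs $\Gamma\subset\Gamma^+$ with the same vertex set $V$. Assume that any two distinct vertices with a common neighbor in $\Gamma$ are adjacent in $\Gamma^+$. Let $\cK$ be the set of cliques of $\Gamma^+$, including the empty one. Let $\St(t)$ consist of $t$ and its neighbors in $\Gamma^+$.

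Put $A=A_\Gamma$. For $T\subset V$, let $A_T=\langle T\rangle$, and let $r_T\colon A\to A_T$ be the retraction killing the other generators. We use the same notation in quotients of $A$.

\begin{lemma}\label{hyp}
Every finite index subgroup of $A$ contains a $Q$-invariant normal subgroup $A^0$ of finite index such that the group
\[
\hA=A/\langle\!\langle A^0\cap A_T\mid T\in\cK\rangle\!\rangle
\]
has the following properties.
\begin{enumerate}
\item[(a)] All the retractions $r_T$, $T\subset V$, descend to $\hA$.
\item[(b)] $\hA\rtimes Q$ is hyperbolic. It has a cubulation in which the $\hA$-stabilizer of each hyperplane is conjugate into some $\hA_{\St(t)}$.
\item[(c)] Every finite subgroup of $\hA$ is conjugate into one of the finite groups $\hA_T$, $T\in\cK$.
\end{enumerate}
\end{lemma}

The proof is given in Subsection \ref{a:hyp}.

\subsection{Construction of a new model}

\begin{proposition}\label{fill}
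Let $\varphi$ be a marking and $B\subset P$ a finite set. Let $U\le P$ be finitely generated, with $\bar\varphi(U)$ contained in a thin subgroup $C$. Then there is a marking $\varphi'$ which agrees with $\varphi$ on $B$, such that:
\begin{enumerate}
\item[(a)] $\bar\varphi'(g)\ne1$ for all $g\in B\setminus\ker\varphi$;
\item[(b)] $\bar\varphi'(U)$ is finite.
\end{enumerate}
Given $g_0\in U\setminus\ker\varphi$ and finitely many primes, we can also make the order of $\bar\varphi'(g_0)$ divisible by these primes.
\end{proposition}

\begin{proof}
Write $\varphi(g)=(b(g),\bar g)$. If $g_0$ is given, add it to $B$.

\step{Step 1. A map to $A_\Gamma\rtimes Q$.}
Take an essential cubulation of $H$, and put $\widetilde V=\cH\sqcup\Omega$. For $s\in S$, let $u(s)$ be the word spelled by a path from $o$ to $\bar so$, followed by a word in $\Omega^{\pm1}$ with abelianization $b(s)$. This extends to a homomorphism $g\mapsto(u(g),\bar g)$ from $P$ to $F(\widetilde V)\rtimes H$, where $F(\widetilde V)$ is free on $\widetilde V$.

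Let $\Sigma\subset\widetilde V$ be a finite set containing the letters of $u(g)$, for $g$ in $B$ and in a finite generating set of $U$. Define graphs $\widetilde\Gamma\subset\widetilde\Gamma_1$ on $\widetilde V$ as follows. In both, crossing hyperplanes are adjacent. In $\widetilde\Gamma$, we also join two vertices lying in a common translate of $\Sigma$ if at least one of them is in $\Omega$. In $\widetilde\Gamma_1$, we also join any two vertices lying in a common translate of $C\Sigma$.

For $L\lhd H$ of finite index, put $Q=H/L$ and $V=L\backslash\widetilde V$. Let $\Gamma\subset\Gamma_1$ be the quotient simple graphs. We claim that a deep enough $L$ has the following properties.
\begin{enumerate}
\item[(L1)] Theorem \ref{special}(b) applies, $Q$ is not metabelian, $\Sigma$ injects into $V$, and $L$ contains no $\bar g\ne1$ with $g\in B$.
\item[(L2)] Every $Q$-orbit in $V$ has two vertices at distance at least $5$ in $\Gamma_1$.
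\item[(L3)] For each $c\in H$ of prime order, there is a $\langle c\rangle L$-invariant set $O_c\subset\Omega$ with $\beta(h)(O_c)\ne0$ for all $h\in cL$.
\end{enumerate}

Property (L1) follows from Theorem \ref{special}.

For (L2), fix $v\in\widetilde V$. Its neighbors in $\widetilde\Gamma_1$ lie in finitely many sets of the form $\Stab(v)v'$ or $\Stab(v)hCv'$. So the elements moving $v$ by at most $4$ lie in a finite union of products as in Lemma \ref{products}. Some $h$ lies outside this union. By Theorem \ref{special}(a), so does the whole coset $hL$ when $L$ is deep enough.

For (L3), take $\omega$ as in $(*)$. Choose $L_0\lhd H$ of finite index with $L_0\omega\cap\supp\beta(c)=\{\omega\}$, and put $O_c=L_0\omega$. Then $h\mapsto\beta(h)(O_c)$ is a homomorphism $\langle c\rangle L_0\to\Z/m$ which does not vanish on $c$. It is enough to take $L$ inside its kernel. By \eqref{conj}, only finitely many $c$ need to be considered.

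Fix such an $L$, and let $\psi\colon P\to A\rtimes Q$ be the induced homomorphism, where $A=A_\Gamma$. Suppose that $g\in B$ and $\varphi(g)=1$. The $\Omega$-letters of $u(g)$ commute in $A$ with all its letters and have exponent sums zero. The remaining word is that of a closed path. Hence $\psi(g)=1$. If $g\in B$ and $\varphi(g)\ne1$, then $\psi(g)\ne1$ by (L1).

\step{Step 2. Excluding torsion with non-trivial image in $Q$.}
We claim that $A$ has a finite index subgroup $A^1$ such that, for $g\in P$ and $p$ prime,
\begin{equation}\label{nolift}
\psi(g)^p\in A^1\quad\Longrightarrow\quad\bar g\in L .
\end{equation}
It is enough to treat separately each of the finitely many cosets $\bar gL$ of prime order $p$.

Suppose first that $\langle\bar g\rangle L$ is torsion-free. By Theorem \ref{special}(c) and compactness, some finite index subgroup $L_1\le L$ contains no $p$-th power of an element of $\bar gL$. The subgraph of $\Gamma$ induced on $L\backslash\cH$ is the crossing graph $\Delta$. The retraction $A\to A_\Delta$ sends $\psi(g^p)$ to the image of $\bar g^p\in L$. By Theorem \ref{special}(b), we can choose $A^1$ so that $\psi(g^p)\in A^1$ would imply $\bar g^p\in L_1$.

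Otherwise $\bar g\in cL$ for some $c$ of order $p$. By (L3), the integer $b(g)(O_c)$ is not divisible by $m$. Hence $b(g^p)(O_c)=p\,b(g)(O_c)$ is not divisible by $pm$. This number is a sum of exponent sums of $\psi(g^p)$. So it suffices that all exponent sums in $A^1$ be divisible by $pm$. The claim follows.

In particular, $\psi(P)$ is torsion-free. The group $A$ is residually a finite $p$-group for every prime $p$. Shrinking $A^1$, we may therefore assume that it is proper and normal in $A\rtimes Q$, that it misses $\psi(B)\setminus\{1\}$, and that the order of $\psi(g_0)$ modulo $A^1$ is divisible by the given primes.

\step{Step 3. The hyperbolic group.}
Join two vertices in $\Gamma^+$ if their distance in $\Gamma_1$ is $1$ or $2$. By (L2), no set $\St(t)$ contains a $Q$-orbit. Take $A^0\le A^1$ and $\hA$ from Lemma \ref{hyp}.

Let $H_0$ be the image of $P$ in $\hA\rtimes Q$. Let $H^+\le\hA\rtimes Q$ be the full preimage of the image of $P$ in $(A/A^0)\rtimes Q$. It has finite index and contains $H_0$. By \eqref{nolift}, every element of prime order in $H^+$ lies in $\hA$.

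The image $T$ of $C\Sigma$ in $V$ belongs to $\cK$, and $\psi(U)\subset A_TQ$. So the image of $U$ in $H^+$ is finite.

Suppose that $D\le\hA$ is normalized by $H_0$ and conjugate into some $\hA_{\St(t)}$. We claim that $D=1$. Choose a minimal $T\subset\St(t)$ such that $D$ is conjugate in $\hA$ into $\hA_T$. Applying the retractions, we see that
\[
T=\{v\in V\mid D\text{ is not conjugate in $\hA$ into }\hA_{V\setminus\{v\}}\}.
\]
Since $H_0$ maps onto $Q$, this set is $Q$-invariant. Hence it is empty, and $D=1$.

By this claim and Lemma \ref{hyp}(c), a finite subgroup of $H^+$ normalized by $H_0$ meets $\hA$ trivially. It has no elements of prime order, so it is trivial. If $H_0$ were elementary, it would therefore embed in the infinite dihedral group, contrary to (L1). Thus $H_0$ is suitable in $H^+$, and $H^+\in\cC$.

The claim also shows that no finite index subgroup of $H_0$ is conjugate into any $\hA_{\St(t)}$. These subgroups are retracts of $\hA$, hence quasiconvex, hence thin.

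\step{Step 4. The cocycle.}
Put $m^+=2|A/A^0|$. For each $T\in\cK$ and each $c\in\hA_T$ of prime order $p$, we define an integral $1$-cochain $\omega_c$ on the Cayley graph of $\hA$.

Choose a minimal $T'\subset T$ with $c'=r_{T'}(c)\ne1$, and choose $t\in T'$. Then $c'$ lies in the kernel of $r_{T'\setminus\{t\}}$. So $\langle c'\rangle$ acts freely on $\hA_{T'}/\hA_{T'\setminus\{t\}}$. Choose a function $f$ from this coset space to $\Z/p$ with $f(c'y)=f(y)+1$. Using $r_{T'}$, regard $f$ as a function on $\hA$. Then
\[
f(cy)=f(y)+1,\qquad f(yv)=f(y)\quad\text{for }v\in V\setminus\{t\}.
\]
For $y\in\hA_{\St(t)}$, let $\kappa(y)\in\{0,\dots,p-1\}$ represent $f(yt)-f(y)$. Give $\omega_c$ the value $m^+\kappa(y)/p$ on the $t$-edge starting at $y$. On all other edges let $\omega_c$ vanish.

The cochain $\omega_c$ is $c$-invariant. Its sum along a path from $1$ to $c$ in $\hA_T$ is congruent to $m^+/p$ modulo $m^+$. If $v$ is adjacent to $t$ in $\Gamma$, then $\kappa(yv)=\kappa(y)$. So $\omega_c$ sums to zero along every defining commutator of $A$.

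Now consider a closed path with labels in some $T''\in\cK$. If $t\notin T''$, then $\omega_c$ vanishes on it. If $t\in T''$, then $T''\subset\St(t)$, and the path lies either entirely inside or entirely outside $\hA_{\St(t)}$. Inside, $\omega_c$ is a coboundary modulo $m^+$. By the presentation of $\hA$, it follows that $\omega_c$ sums to zero modulo $m^+$ along every closed path.

The group $\hA\rtimes Q$ acts on the Cayley graph. Let $\Omega^+$ be the set of all translates of the finitely many cochains $\omega_c$. The stabilizer of $\omega_c$ is commensurable with $\hA_{\St(t)}$ and has finitely many orbits on its support. Hence each edge lies in the support of only finitely many members of $\Omega^+$.

For $a\in A$, $q\in Q$ and $\omega\in\Omega^+$, let $b^+(aq)(\omega)$ be the sum of $\omega$ along the path from $1$ labeled by a word for $a$. Then $b^+\colon A\rtimes Q\to\Z[\Omega^+]$ is a well-defined cocycle. Modulo $m^+$ it descends to a cocycle $\beta^+$ on $\hA\rtimes Q$, and $\beta^+(c)(\omega_c)\ne0$.

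Every element of prime order in $H^+$ is conjugate in $\hA$ to one of the elements $c$ above. So $(H^+,\Omega^+,m^+,\beta^+)$ is a model, and $H_0$ is ample by Step 3.

\step{Step 5. Conclusion.}
The cocycle $b^+\circ\psi$ defines a homomorphism $\varphi^+\colon P\to\tH^+$ which factors through $\psi$. It has all the required properties, except that it need not map onto $H^+$. Apply Corollary \ref{absorb} to $\tH_0=\varphi^+(P)$. Let $\Phi$ consist of $\varphi^+(B)$ and of lifts, in $\varphi^+(U)$, of all elements of the finite image of $U$. Then $\varphi'=\theta\varphi^+$ is the required marking.
\end{proof}

\section{Solving equations}\label{s:eq}

\begin{proposition}\label{eq}
Let $\varphi$ be a marking, $B\subset P$ a finite set, and $g\in P$. Let $w$ be a non-trivial element of a free group. Then there is a marking $\varphi'$ which agrees with $\varphi$ on $B$, such that the equation $w=\varphi'(g)$ has a solution in $\varphi'(P)$.
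\end{proposition}

\begin{proof}
We may assume that $\varphi(g)\ne1$. Replace each variable of $w$ by a commutator of two new variables. We denote the result again by $w$. It is a non-trivial element of a finitely generated free group $F$.

It is enough to embed $\tH$ in the group $\tH^+$ of a model, so that $H$ is ample in $H^+$ and $w=\varphi(g)$ is solvable in $\tH^+$. Indeed, the original equation then has a solution in $[\tH^+,\tH^+]$, and Corollary \ref{absorb} moves this solution into the image of $P$.

Write $w=w_0^l$, where $w_0$ is not a proper power, and $\varphi(g)=(\xi,c)$. By Proposition \ref{fill}, we may assume that $c$ has finite order $n\ge2$ and that every prime divisor of $l$ divides $n$.

The one-relator group $D=F/\langle\!\langle w^n\rangle\!\rangle$ is hyperbolic and cubulated \cite{Wise}. In $D$, the element $w$ has order $n$, and every element of finite order is conjugate into $\langle w_0\rangle$. So every element of prime order is conjugate into $\langle w\rangle$. Put
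\[
H^+=H*_{c=w}D.
\]
This group is hyperbolic, and its elements of prime order are conjugate into $H$. It is cubulated by a tree of copies of a cubulation of $D$ and an essential cubulation of $H$, joined by edges. The action on the Bass--Serre tree shows that $H$ is suitable in $H^+$, and that no finite index subgroup of $H$ stabilizes a hyperplane. In particular, $H^+\in\cC$.

\step{A representation of $F$.}
Truncate the Magnus expansion of $F$ just above the lowest degree occurring in $w-1$. Reduce it modulo $nd$, where $d$ is the greatest common divisor of the coefficients of $w$ in that degree. This gives a finite quotient of $F$ in which $w$ is central of order $n$. Hence there is a homomorphism $F\to(\Z/n)\wr\Sym(Y_1)$, with $Y_1$ finite, which sends $w$ to the constant function $1$.

Next, let $R$ be the last term of the derived $2$-series of $F$ which contains $w$. In $R/[R,R]$, the element $w$ is $a$ times a primitive element, for some $a\ge1$. Choose $\chi\colon R\to\Z$ with $\chi(w)=a$, and induce it to a homomorphism $F\to\Z\wr\Sym(F/R)$.

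Combining the two maps, with $Y=Y_1\times F/R$, we get a homomorphism
\begin{equation}\label{rep}
F\to(\Z/n\times\Z)\wr\Sym(Y),\qquad w\mapsto\big((1,a_y)\big)_{y\in Y}.
\end{equation}
Here all $a_y$ are divisible by $a$, and one of them equals $a$.

\step{The new model.}
Embed $\tH$ in $\Z[\Omega\times Y]\rtimes H$ by $(\eta,h)\mapsto((na_y\eta)_{y\in Y},h)$. Modulo $m^+=nam$, the first component depends only on $h$ and satisfies $(*)$.

Let $\Sigma\subset\Omega$ be a finite $c$-invariant set containing $\supp\xi$, and put $Z=\Sigma\times Y$. Write
\[
n\xi=\xi'+(1-c)\zeta,\qquad\text{where }\xi'=\sum_{i=0}^{n-1}c^i\xi,\quad\zeta\in\Z[\Sigma].
\]
The map $(i,j)\mapsto(j\xi',c^i)$ is a homomorphism $\Z/n\times\Z\to\Z[\Sigma]\rtimes\langle c\rangle$. Apply it to each coordinate in \eqref{rep}, and conjugate by $(a_y\zeta)_{y\in Y}$. We obtain a homomorphism
\[
F\to\Z[Z]\rtimes\Sym(Z),\qquad w\mapsto\big((na_y\xi)_{y\in Y},\,c\times\mathrm{id}\big).
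\]
Since $\xi'\equiv\beta(c^n)=0\bmod m$, its reduction modulo $m^+$ factors through $D$. In particular, $Z$ is a $D$-set.

Consider the graph with vertex set $(H^+\times_H(\Omega\times Y))\sqcup(H^+\times_DZ)$ and edge set $H^+\times_{\langle c\rangle}Z$. Let $\Omega^+$ be its set of components. The graph immerses in the Bass--Serre tree, so each component embeds there as a subtree. Hence $\Omega\times Y$ embeds in $\Omega^+$.

The stabilizer of a component acts cocompactly on this subtree. Its vertex groups are quasiconvex in conjugates of $H$ or $D$. As the splitting is over a finite group, normal forms show that the stabilizer is undistorted, hence quasiconvex. Its intersection with $H$ is finite or is a point stabilizer in $\Omega$. Therefore it is thin and contains no finite index subgroup of $H$.

We now have homomorphisms from $\tH$ and from $F$ to $\Z[\Omega^+]\rtimes H^+$ which send $\varphi(g)$ and $w$ to the same element. Their reductions modulo $m^+$ define a cocycle $\beta^+$ on $H^+$. Thus $(H^+,\Omega^+,m^+,\beta^+)$ is a model with the required properties.
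\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:proof}

\subsection{The general scheme}
Fix an epimorphism $P\to G_0$. Consider the following countable list of requirements on a homomorphism $\varphi$ defined on $P$.
\begin{enumerate}
\item[$(A_n)$] There is a finitely supported rational probability measure $\mu$ on $P$ with $\|\varphi_*(\mu s)-\varphi_*\mu\|_1<1/n$ for all $s\in S$.
\item[$(S_g)$] The element $\varphi(g)$ is trivial or normally generates $\varphi(P)$.
\item[$(T_U)$] The group $\varphi(U)$ is virtually abelian or equal to $\varphi(P)$.
\item[$(V_{g,w})$] The equation $w=\varphi(g)$ has a solution in $\varphi(P)$.
\end{enumerate}
Here $n\ge1$, $g\in P$, $U\le P$ is finitely generated, and $w$ is a non-trivial word.

If $\varphi$ satisfies a requirement, then this is \emph{witnessed} by finitely many elements of $\ker\varphi$: every homomorphism killing them satisfies the requirement too. For instance, $\varphi(U)$ is virtually abelian if and only if $\varphi$ kills the commutators of the generators of some finite index subgroup of $U$. Possible witnesses can be enumerated.

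\begin{lemma}\label{dense}
Let $\varphi$ be a marking with $\varphi(P)$ perfect, and let $B\subset P$ be finite. Then each requirement is satisfied by some marking which agrees with $\varphi$ on $B$.
\end{lemma}

\begin{proof}
Add to $B$ relations which witness that $\varphi(P)$ is perfect. Then all the markings below have perfect image, contained in $[\tH,\tH]$.

\step{Requirement $(V_{g,w})$.} This is Proposition \ref{eq}.

\step{Requirement $(T_U)$.} If $\bar\varphi(U)$ is ample, apply Corollary \ref{absorb} to $\tH_0=\varphi(U)$ and $\Phi=\varphi(B\cup S\cup\{1\})$. Otherwise, by Lemma \ref{dich}, Proposition \ref{fill} applies to a finite index subgroup of $U$. Then $\varphi'(U)$ is virtually abelian by Lemma \ref{tf}.

\step{Requirement $(S_g)$.} Suppose that $\varphi(g)\ne1$. By Proposition \ref{fill}(a), we may assume that $\bar\varphi(g)\ne1$. The normal closure of $\varphi(g)$ in $\varphi(P)$ then has ample image, by Lemma \ref{dich}. Apply Corollary \ref{absorb} to it, with the same $\Phi$ as above.

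\step{Requirement $(A_n)$.} Fix $\varepsilon<1/(3n)$. Take an essential cubulation of $H$, a hyperplane $k$, and paths $p_s$ from $o$ to $\bar so$ for $s\in S$. For $L\lhd H$ of finite index, consider the Cayley graph of $H/L$ with respect to $S$. Delete the $s$-edge starting at $Lh$ whenever $hp_s$ crosses a member of $Lk$.

The proportion of deleted edges is $O(1/[H:L\Stab(k)])$. By Theorem \ref{special}(a), it can be made arbitrarily small. So for some $L$, the remaining graph has a component with vertex set $Y$ in which at most $\varepsilon|Y|$ outgoing edges are missing.

Let $U\le P$ be the finitely generated group of labels of loops in this component at a vertex $Lh_0$. The group $h_0\bar\varphi(U)h_0^{-1}\le L$ preserves the convex set of vertices which are not separated from $h_0o$ by any member of $Lk$. The $L$-stabilizer of this set acts on it cocompactly, so it is quasiconvex. It has infinite index, because the set lies in a half-space of an essential complex. By Proposition \ref{fill}, there is a marking $\varphi'$ which agrees with $\varphi$ on $B$ and for which $\varphi'(U)$ is virtually abelian.

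For $y\in Y$, let $t_y\in P$ label a path in the component from $Lh_0$ to $y$. Each $s$-edge from $y$ to $y'$ gives an equality $t_ys=ut_{y'}$ with $u\in U$. Since $\varphi'(U)$ is amenable, there is a finitely supported rational probability measure $\nu$ on $U$ with $\|\varphi'_*(\nu u)-\varphi'_*\nu\|_1<\varepsilon$ for these finitely many $u$. Put $\mu=|Y|^{-1}\sum_y\nu t_y$. Then $\|\varphi'_*(\mu s)-\varphi'_*\mu\|_1\le3\varepsilon$ for all $s\in S$.
\end{proof}

\subsection{Definition of $G$}
The group $G_0$ belongs to $\cC$. Since it is torsion-free, it is the group of a model with $\Omega=\emptyset$. Let $B_0\subset P$ be a finite set containing defining relators of $G_0$, a word which is non-trivial in $G_0$, and words for all $x^{-1}y$ with $x,y$ in the prescribed finite set.

Apply Proposition \ref{sc} with $N=G_0$ and $\tH_0=[G_0,G_0]$, taking for $\Phi$ the image of $B_0\cup S\cup\{1\}$. We get a marking $\varphi_1$ with perfect image which agrees with $P\to G_0$ on $B_0$. Let $B_1\supset B_0$ be a finite set containing witnesses of perfectness.

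Enumerate the requirements effectively. Given $\varphi_i$ and $B_i$, use Lemma \ref{re} to search for a marking $\varphi_{i+1}$ which agrees with $\varphi_i$ on $B_i$, together with witnesses of the $i$-th requirement. By Lemma \ref{dense}, this search terminates. Let $B_{i+1}$ consist of $B_i$, these witnesses, and all words of length at most $i+1$.

Let $G$ be the quotient of $P$ by the normal subgroup of all elements killed by $\varphi_i$ for all large $i$.

\subsection{Main properties of $G$}
An element of $B_i$ is trivial in $G$ if and only if it is killed by $\varphi_i$. Hence the word problem in $G$ is decidable. By the choice of $B_0$, the group $G$ is a non-trivial quotient of $G_0$, and the prescribed finite set injects into it.

If $g^k=1$ in $G$ with $k\ge1$, then $\varphi_i(g)^k=1$ for all large $i$. By Lemma \ref{tf}, $g=1$ in $G$. So $G$ is torsion-free, and therefore infinite.

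Finally, $P\to G$ kills all the witnesses, so it satisfies all the requirements. The requirements $(A_n)$ are Reiter's criterion for amenability. The requirements $(S_g)$, $(T_U)$ and $(V_{g,w})$ give simplicity, (ii) and (iii), respectively. This completes the proof of Theorem \ref{main}.\qed

\section{Appendix}

\subsection{Proof of Lemma \ref{alt}}\label{a:alt}
Let $B\subset H$ be a finite set containing $1$, a generating set, and representatives of the conjugacy classes of elements of prime order. Put $F=BB^{-1}$.

By Lemma \ref{elements}(b), there are $x_1,x_2\in H$ of infinite order such that the boundary points $fx_i^{\pm\infty}$, for $f\in F$ and $i=1,2$, are pairwise distinct. Let $\ell_i$ be a combinatorial axis of $x_i$. Fix paths from $o$ to each $\ell_i$ and to each $bo$, $b\in B$.

Take a hyperplane crossing $\ell_i$. No non-zero power of $x_i$ stabilizes it, so its translates by high powers of $x_i$ converge to $x_i^{+\infty}$. Let $k_i$ be such a translate, far enough out. Then the hyperplanes $fk_i$ are pairwise disjoint and miss the fixed paths. Moreover, $fk_i$ crosses $\ell_j$ only if $f=1$ and $i=j$.

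Write $[k]$ for the $L$-orbit of a hyperplane $k$. Double cosets of quasiconvex subgroups are separable, so a deep enough $L$ has the following properties.
\begin{itemize}
\item The classes $[fk_i]$ are distinct. No two members of their union cross, and none of them meets the fixed paths.
\item Among these classes, only $[k_j]$ meets $\ell_j$, and all its members cross $\ell_j$ in the same direction.
\end{itemize}

Let $\gamma_i\in L$ be a positive power of $x_i$. Then some path from $o$ to $\gamma_io$ crosses $[k_i]$ with algebraic multiplicity $e_i\ne0$, and meets none of the other classes $[fk_j]$.

For a large prime $p$, put
\[
Y=(H/L)\times\{1,\dots,2p\},\qquad \Lambda=(BL/L)\times\{1,\dots,2p\}.
\]
The group $H$ acts on the first factor of $Y$. Choose $p$-cycles $\sigma_1,\sigma_2$ supported in $\Lambda$ whose supports meet in exactly one point. We choose them so that the union $\Lambda'$ of the supports contains $(BL/L)\times\{1\}$. They generate $\Alt(\Lambda')$.

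For a hyperplane $k$, let $\tau_k\in\Sym(Y)$ be the product of the permutations $g\sigma_ig^{-1}$ over all pairs $(gL,i)$ with $k\in g[k_i]$. Such a factor can move points over $hL$ only if $h^{-1}k\in[b^{-1}k_i]$, where $b\in B$ and $hL=gbL$. Hence the factors of $\tau_k$ have disjoint supports. For the same reason, $\tau_k$ and $\tau_{k'}$ have disjoint supports when $k$ crosses $k'$. Also $\tau_{hk}=h\tau_kh^{-1}$.

Therefore we get a new action of $H$ on $Y$ by setting
\[
h*y=\tau_{j_1}^{\epsilon_1}\cdots\tau_{j_r}^{\epsilon_r}(hy),
\]
where $j_1^{\epsilon_1}\cdots j_r^{\epsilon_r}$ is the word spelled by a path from $o$ to $ho$. The permutation $\tau_k$ fixes $\Lambda$ pointwise unless $k$ lies in some $[fk_i]$. So $\gamma_i$ acts on $\Lambda$ as $\sigma_i^{e_i}$, and $b*(L,1)=(bL,1)$ for $b\in B$. If $p>|e_1|,|e_2|$, then $\langle\gamma_1,\gamma_2\rangle$ induces $\Alt(\Lambda')$ on $\Lambda'$.

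Take a maximal system of proper blocks in the $H$-orbit containing $\Lambda'$. If two points of $\Lambda'$ lay in one block, then all of $\Lambda'$ would. That block would be invariant under $B$, which is impossible. Hence $\Lambda'$ injects into the set of blocks. In particular, the non-trivial elements of $B$ act non-trivially on blocks, so the kernel of this action is torsion-free.

The action on blocks is primitive, of degree $n$ with $2p-1\le n\le2p|H/L|$. Its image has order at least $(2p-1)!/2$, which exceeds $4^n$ for large $p$. By \cite{PS}, a primitive group of degree $n$ and order greater than $4^n$ contains $\Alt(n)$.\qed

\subsection{Proof of Lemma \ref{hyp}}\label{a:hyp}
We abbreviate $T\setminus\{v\}$ to $T-v$.

\step{An auxiliary wreath product.}
Let $u,v\in T$ be distinct and non-adjacent in $\Gamma$. Suppose that we have quotients $F_{T-v}$ and $F_{T-u}$ of $A_{T-v}$ and $A_{T-u}$ which retract onto a common subgroup $C=F_{T-u-v}$. Write $F_{T-v}=M_u\rtimes C$ and $F_{T-u}=M_v\rtimes C$, and put
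\[
W_{uv}(T)=(M_u\wr M_v)\rtimes C .
\]
Here the wreath product is restricted, $M_u$ is its coordinate subgroup at $1$, and $C$ acts through its actions on both factors.

This group is a quotient of $A_T$. It contains $F_{T-v}$ and $F_{T-u}$, and no non-trivial element of $M_u$ commutes in it with a non-trivial element of $M_v$. If $u,v\in T'\subset T$, then $T'$ generates in it the group $W_{uv}(T')$ built from the corresponding subgroups.

\step{Definition of $A^0$.}
Let $A^1$ be a $Q$-invariant normal subgroup of finite index inside the given subgroup. By induction on $|T|$, we define $N_T\lhd A_T$ of finite index, and $F_T=A_T/N_T$, so that
\begin{equation}\label{comp}
r_{T'}(N_T)\subset N_{T'}\subset N_T\quad\text{for }T'\subset T .
\end{equation}
Namely, put
\[
N_T=A_T\cap A^1\cap\bigcap_{t\in T}r_{T-t}^{-1}(N_{T-t})\cap\bigcap_{(u,v)}\ker\big(A_T\to W_{uv}(T)\big),
\]
where $(u,v)$ runs over all ordered pairs as above.

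To verify \eqref{comp}, we must show that $N_{T-t}\subset N_T$. Only the last intersection needs comment. The image of $A_{T-t}$ in $W_{uv}(T)$ is $F_{T-t}$ if $t\in\{u,v\}$, and is $W_{uv}(T-t)$ otherwise. In both cases $N_{T-t}$ is killed.

Put $A^0=N_V$. It is $Q$-invariant, and $A^0\cap A_T=N_T$. Part (a) follows from \eqref{comp}, and $\hA_T=F_T$ for $T\in\cK$.

Now build $W_{uv}(V)$ from the possibly infinite groups $\hA_{V-v}$ and $\hA_{V-u}$. Every $N_T$ with $T\in\cK$ is killed in it, by the same argument. So it is a quotient of $\hA$, and we obtain the following property.
\begin{enumerate}
\item[(W)] Let $u\ne v$ be non-adjacent in $\Gamma$, and write $\hA_{V-v}=M_u\rtimes\hA_{V-u-v}$ and $\hA_{V-u}=M_v\rtimes\hA_{V-u-v}$. If $a\in M_u$ and $b\in M_v$ commute in $\hA$, then $a=1$ or $b=1$.
\end{enumerate}

\step{The cube complex.}
Let $X$ have a vertex of \emph{type} $T$ for each coset $g\hA_T$ with $T\in\cK$, and a cube for each interval $[g\hA_T,g\hA_{T'}]$ with $T\subset T'\in\cK$. The group $\hA\rtimes Q$ acts on $X$ properly and cocompactly. The complex is simply connected, because $\hA$ is the colimit of the groups $\hA_T$, $T\in\cK$, and the fundamental domain is a cone \cite[II.12.20]{BH}.

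The link of the vertex $\hA_T$ is a join of two complexes. One is the link of $T$ in the flag complex of $\Gamma^+$. The other is the nerve of the cosets $g\hA_{T-t}$, for $g\in\hA_T$ and $t\in T$. Here we use the equality $\hA_I\cap\hA_J=\hA_{I\cap J}$, which follows from (a).

To see that the nerve is flag, suppose that $a\in\hA_I$ and $b\in\hA_J$ lie in one coset of $\hA_K$. Applying $r_I$ to $a^{-1}b$ shows that $r_I(b)\in\hA_{I\cap J}$ lies in the same coset. So three pairwise intersecting cosets have a common point, and by induction so does any finite number. Thus $X$ is CAT(0).

The group $\hA$ preserves types, so its finite subgroups fix vertices. This proves (c).

An edge joining vertices of types $T-t$ and $T$ is \emph{labeled} by $t$. Labels are constant along a hyperplane. The edges dual to a hyperplane labeled by $t$ lie in one coset of $\hA_{\St(t)}$. This gives the statement on stabilizers in (b).

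\step{Hyperbolicity.}
By \cite[Theorem 3.1]{Gen}, it is enough to bound the size of square grids isometrically embedded in $X$. Along an edge path, each edge either adds its label to the type or removes it. A \emph{$u$-peak} is a subpath which starts by adding $u$, ends by removing $u$, and has no other edge labeled by $u$.

\step{Claim 1. A long enough geodesic has a $u$-peak and a $u'$-peak for some distinct $u,u'$ which are not adjacent in $\Gamma^+$.}

A label without a peak occurs at most twice. So a long geodesic has a subpath of length greater than $2|V|$ all of whose labels have peaks. Suppose that these labels form a clique in $\Gamma^+$. Then the union $T$ of the types of the vertices of the subpath is a clique as well. The subpath therefore stays within distance $|V|$ of one vertex of type $T$. This contradicts its being geodesic.

\step{Claim 2. If the rows of a grid have a $u$-peak and its columns have a $v$-peak, then $u$ and $v$ are adjacent in $\Gamma$.}

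The two labels of a square are distinct, so no label occurs both in a row and in a column. Suppose that $u$ and $v$ are not adjacent, and consider the rectangle spanned by the two peaks. Its bottom and top sides lie in cosets of $\hA_{V-v}$. Its left and right sides lie in cosets of $\hA_{V-u}$. After a translation, these four cosets are
\[
\hA_{V-v},\quad b\hA_{V-v},\quad\hA_{V-u},\quad a\hA_{V-u},\qquad a\in M_u,\ b\in M_v .
\]
The top right corner gives $ab'c_1=ba'c_2$, with $a'\in M_u$, $b'\in M_v$ and $c_1,c_2\in\hA_{V-u-v}$. The retractions give $c_1=c_2$, $a'=a$ and $b'=b$. So $a$ and $b$ commute. By (W) and symmetry, we may assume that $a=1$.

The map $g\hA_T\mapsto r_{V-u}(g)\hA_{T-u}$ sends edges to edges or vertices, and collapses the edges labeled by $u$. It fixes both ends of the bottom side. So this side is not geodesic, a contradiction.

Now suppose that there is a large grid. By Claim 1, its rows have a $u$-peak and a $u'$-peak, with $u\ne u'$ non-adjacent in $\Gamma^+$, and its columns have a $v$-peak. By Claim 2, $v$ is a common neighbor of $u$ and $u'$ in $\Gamma$. This contradicts the assumption on $\Gamma^+$. Hence $X$ is hyperbolic.\qed

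\end{document}
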